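\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\Dirac}{\boldsymbol{\delta}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\title{\Large\textbf{Quantitative particle approximation of the Navier--Stokes equations with no-slip boundary condition}}
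\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Chorin's random vortex method (1973) converges in the presence of solid walls. Vortices interact through a mollified Biot--Savart kernel, perform random walks, disappear when they leave the fluid, and are created on the wall so as to cancel the slip. In any smooth bounded planar domain, possibly with obstacles, and for any initial velocity of finite energy, the velocity of the particle system converges in the energy norm to the no-slip solution of the Navier--Stokes equations. For smooth solutions, about $N$ vortices give an error of order almost $N^{-1/4}$. In dimension three we obtain an algebraic rate, as long as the solution is smooth, for a version of the method with a cut-off on vortex stretching.

The proofs use the fact that absorption followed by creation is an orthogonal projection for the kinetic energy. The energy dissipated by the random walk then controls both the error and the number of vortices created.
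\end{abstract}

\noindent\textbf{MSC2020 subject classification:} 60K35, 65C35, 76M23, 35Q30.

\section{Introduction and main results}

We study the approximation by stochastic particle systems of the Navier--Stokes equations in a domain with solid walls,
\begin{equation}\label{eq:NS}
\begin{cases}
\partial_t u+u\cdot\nabla u+\nabla\pi=\Delta u,\quad \nabla\cdot u=0, & t>0,\ x\in D,\\
u=0, & t>0,\ x\in\partial D,
\end{cases}
\end{equation}
with initial velocity $u_0$. Here $D\subset\R^d$, $d\in\{2,3\}$, is a bounded connected open set with $C^\infty$ boundary. The viscosity is set to $1$ by scaling, and nothing is assumed to be small.

In the whole plane, the vorticity solves a nonlinear Fokker--Planck equation with the Biot--Savart kernel $K$. Olivera, Richard and Toma\v sevi\'c \cite{ORT} approximate such equations, at an algebraic rate, by $N$ Brownian particles whose interaction is mollified at the scale $N^{-\alpha}$. They propose to turn this into a numerical method by discretising time. Most flows of interest, however, are bounded by walls, and the walls are the source of their vorticity. The vorticity then has no local boundary condition, and particles have to be created.

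Chorin \cite{Chorin} introduced the random vortex method for this very situation. At each time step he computes the slip of the current flow along the wall and cancels it with new vortices. All vortices are then transported and given a Gaussian displacement, and those that leave the fluid are discarded. Without walls, convergence has been known since the 1980s \cite{MP,Goodman,Long}. With walls it has, to our knowledge, remained open. The obstacle is that creation is a feedback with no small parameter. The whole slip is cancelled at every step, including the slip caused by sampling errors, and every new vortex causes further errors. The obvious estimate allows the number of vortices to grow by a fixed factor at each step.

We prove the following.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item In dimension two, the method converges to \eqref{eq:NS} on every bounded time interval and for every initial velocity of finite energy. The rate is algebraic for smooth solutions. The drift needs no cut-off, and the vortices are never merged or resampled.
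\item In dimension three, a version of the method with a cut-off on the stretching converges at an algebraic rate as long as the solution is smooth.
\end{enumerate}
The idea is to extend the velocity by zero outside $D$. Its curl then consists of the interior vortices and of exactly the sheet that Chorin creates, so that absorption followed by creation is an orthogonal projection in $L^2(\R^d)$. A field with a jump across the wall loses energy quickly under the heat flow. The dissipation therefore bounds the slip, and with it the number of births. A vortex born on the wall has a short expected life, which bounds the population. The population in turn bounds the noise in the energy balance, and these estimates close.

\subsection{Notations}

\begin{itemize}[leftmargin=*]
\item Fields defined on $D$ are extended by zero. We write $\|\cdot\|$ for the norm of $L^2(\R^d)$, $\|\cdot\|_q$ for that of $L^q(\R^d)$, and $\langle\cdot,\cdot\rangle$ for the scalar product or the duality bracket. The outer normal of $D$ is $\nn$, the surface measure of $\partial D$ is $\sigma$, and $\Dirac_x$ is a Dirac mass.

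\item $\HH$ is the space of fields of $L^2(\R^d)$ that are divergence-free in $\R^d$ and vanish outside $D$. The orthogonal projection onto $\HH$ is $P$. The Stokes operator is $Lw=-P(\one_D\Delta w)$, defined on $\HH\cap H^1_0(D)\cap H^2(D)$.

\item We fix $\alpha>0$ and a smooth compactly supported probability density $V$, and set
\[
h=\frac1N,\qquad \delta=N^{-\alpha},\qquad k=\delta^2,\qquad V^N=\delta^{-d}V(\cdot/\delta).
\]
These are the strength of a vortex, its radius, the time step and the mollifier.

\item $S_\theta=e^{\theta k\Delta}$ is the heat semigroup of $\R^d$, and $S=S_1$. For $f,g\in L^2(\R^d)$,
\[
\cE(f,g)=\frac1k\langle f,g-Sg\rangle,\qquad [f]=\cE(f,f)^{1/2},\qquad \|f\|_*=\big(\|f\|\,[f]\big)^{1/2}.
\]
In the plane, $[f]$ and $\|f\|_*$ will play the roles of the $H^1$ and $L^4$ norms.

\item If $d=2$, then $\nabla^\perp=(\partial_2,-\partial_1)$ and $K=-\frac1{2\pi}\nabla^\perp\log|x|$. Thus $\langle\curl v,\chi\rangle=\langle v,\nabla^\perp\chi\rangle$.
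\end{itemize}

\subsection{Setting}

Let $d=2$. For $u_0\in\HH$, equation \eqref{eq:NS} has a unique solution $u\in C(\R_+;\HH)\cap L^2(\R_+;H^1_0(D))$. It is $C^\infty$ on $(0,\infty)\times\overline D$ and satisfies $\|u_t\|^2+2\int_0^t\|\nabla u_s\|^2ds=\|u_0\|^2$; see \cite[Ch.~III]{Temam}.

Let $O_1,\dots,O_J$, $J\ge0$, be the obstacles, that is, the bounded components of $\R^2\setminus D$. Call \emph{stream function} a continuous function on $\R^2$ that is smooth on $\overline D$, constant on each obstacle and zero on the unbounded component of $\R^2\setminus D$. Let $\varphi_1,\dots,\varphi_J$ be a basis of the stream functions harmonic in $D$, with $\nabla\varphi_1,\dots,\nabla\varphi_J$ orthonormal. Let $G_D=\int_0^\infty e^{t\Delta_D}dt$ be the Dirichlet Green operator. The flow induced by a finite signed measure $\mu$ on $\R^2$ is
\begin{equation}\label{eq:K}
\cK\mu=\nabla^\perp\Big(G_D(\one_D\mu)+\sum_{j=1}^J\langle\mu,\varphi_j\rangle\varphi_j\Big).
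\end{equation}
It is divergence-free, tangent to the wall, and characterised by $\langle\cK\mu,\nabla^\perp\varphi\rangle=\langle\mu,\varphi\rangle$ for all stream functions $\varphi$. In particular,
\begin{equation}\label{eq:proj}
\cK(\curl y)=Py\qquad\text{if } y\in L^2(\R^2)\text{ and }\curl y\text{ is a finite measure.}
\end{equation}
Denoting by $\mathsf p$ the Poisson kernel of $D$, we have in $\R^2$
\begin{equation}\label{eq:sheet}
\curl\cK\mu=\one_D\mu+\gamma[\mu]\,\sigma,\qquad
\gamma[\mu]=\int\gamma_x\,\mu(dx),\qquad
\gamma_x=-\one_D(x)\,\mathsf p(x,\cdot)+\sum_j\varphi_j(x)\,\partial_\nn\varphi_j .
\end{equation}
Up to orientation, the vortex sheet $\gamma[\mu]$ is the slip velocity of $\cK\mu$. Its integral over $\partial O_j$ is $\mu(O_j)$, and the measure $\curl\cK\mu$ has total mass zero.

A \emph{vortex} is a pair $(X,\Gamma)$ with $X\in\R^2$ and $\Gamma=\pm h$. A finite family of vortices defines the measure $\sum_i\Gamma_i\Dirac_{X_i}$.

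\begin{definition}[The random vortex system]\label{def:sys}
Given the family $\mu^n$ at time $nk$, perform the following operations.
\begin{enumerate}[label=(\roman*)]
\item \emph{Absorption.} Remove the vortices that are not in $D$.
\item \emph{Creation.} Go once around each component of $\partial D$ from a fixed point. Keep track of the integral of $\gamma[\mu^n]$ minus the circulation already created on this component. Each time this quantity reaches $\pm h$, create a vortex of circulation $\pm h$ at the current point. Let $\omega^n$ be the family of surviving and new vortices.
\item \emph{Motion.} Let $U^n=K*V^N*\omega^n$. Obtain $\mu^{n+1}$ by moving each vortex of $\omega^n$ according to
\begin{equation}\label{eq:move}
X_i\longmapsto X_i+k\,U^n(X_i)+\sqrt{2k}\,\mathcal G^n_i ,
\end{equation}
where the $\mathcal G_i^n$ are independent standard Gaussian vectors, independent of $\mu^0$.
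\end{enumerate}
We set $U^{(N)}_t=U^{\lfloor t/k\rfloor}$, and we denote by $Nm_n$ the number of vortices of $\mu^n$.
\end{definition}

Step \eqref{eq:move} is the Euler scheme for the moderately interacting system of \cite{ORT}, with signed particles and without cut-off. In (ii), the integral of $\gamma[\mu^n]$ over each component belongs to $h\mathbb Z$, so the remainder is zero at the end of the loop. Hence $\omega^n$ has total mass zero. An integration by parts along $\partial D$ gives
\begin{equation}\label{eq:quant}
|\langle\omega^n-\curl\cK\mu^n,\chi\rangle|\le h\,\|\nabla\chi\|_{L^1(\partial D)} .
\end{equation}
At most $N\|\gamma[\mu^n]\|_{L^1(\partial D)}$ vortices are created. Since $\sup_x\|\gamma_x\|_{L^1(\partial D)}<\infty$, we have $m_{n+1}\le Cm_n$, and the system is defined for all times.

Our assumption on the initial condition is the following.

\medskip
\noindent$(\mathbf A)$: \emph{The family $\mu^0$ consists of a deterministic number $Nm_0$ of independent vortices, with $m_0\le N^{\alpha/2}$. Its mean is $\EE\mu^0=\curl u_0^N$, where $u_0^N\in\HH$ and $\|u_0^N-u_0\|\to0$.}
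\medskip

If $\curl u_0$ is a finite measure on $\R^2$, one can sample it directly, with $u_0^N=u_0$ and $m_0$ bounded. For a general $u_0\in\HH$, one samples a sequence of smooth approximations that converges slowly enough.

\subsection{First main result: convergence in dimension two}

\begin{theorem}\label{th:conv}
Let $d=2$, $0<\alpha<\frac25$ and $u_0\in\HH$, and assume $(\mathbf A)$. Then for every $T>0$,
\[
\sup_{t\le T}\|U^{(N)}_t-u_t\|^2+\int_0^T\|\nabla U^{(N)}_t-\nabla u_t\|^2\,dt\ \xrightarrow[N\to\infty]{}\ 0\qquad\text{in probability.}
\]
\end{theorem}

Since $\curl U^n=V^N*\omega^n$, the mollified empirical measure converges to the vorticity in $L^2([0,T]\times\R^2)$, up to the wall. The theorem allows initial vortex sheets and initial slip, as in the impulsively started flows computed in practice.

\begin{theorem}\label{th:rate}
Assume in addition that $u\in C^3([0,T]\times\overline D)$, that $u_0^N=u_0$ and that $m_0$ is bounded. Then for every $\eps>0$ there is $C$ such that, for all $N$,
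\[
\Big\|\,1\wedge\sup_{t\le T}\|U^{(N)}_t-u_t\|\,\Big\|_{L^2(\Omega)}\le C\,N^{-\varrho+\eps},
\qquad
\varrho=\min\Big(\alpha,\ \frac12-\alpha,\ 1-\frac{5\alpha}2\Big).
\]
If $\alpha\le\frac13$, then with probability tending to one, the time average over $[0,T]$ of the number of vortices of $\omega^n$ is at most $N^{1+\eps}$.
\end{theorem}

The best exponent is $\varrho=\frac14$, for $\alpha=\frac14$. The error is then, up to $N^\eps$, the square root of the time step.

\begin{remark}
Implementations of Chorin's method differ in their details. We use vortices of equal strength, a radius of order $\sqrt k$, and the exact slip of the point vortices. We do not treat the variant in which vortices are reflected, exterior domains, or the range $\frac25\le\alpha<\frac12$. Our constants are not uniform in the Reynolds number.
\end{remark}

\paragraph{Related works.}
In the absence of walls, convergence was proved by Marchioro and Pulvirenti \cite{MP}, and with algebraic rates by Goodman \cite{Goodman} and Long \cite{Long}. The unregularised system is treated in \cite{Osada,FHM,JW}, and mollified systems in \cite{Meleard,FOS,ORT}. Branching in the bulk was recently added to the last approach in \cite{CRT}.

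With walls, the deterministic skeleton of the method was formulated as a product formula by Chorin, Hughes, McCracken and Marsden \cite{CHMM}. Benfatto and Pulvirenti \cite{BP} proved its convergence in the half-plane, without particles. Beale and Greengard \cite{BG} analysed a splitting whose viscous step solves the no-slip Stokes problem exactly. Hald \cite{Hald} proved convergence of a random method with creation for a one-dimensional model. The closest particle results are those of Jourdain and M\'el\'eard \cite{JM} and of Grotto, Luongo and Maurelli \cite{GLM}. There the flux of vorticity through the wall is \emph{prescribed}, so that the feedback is absent and the limit is not the no-slip problem. Probabilistic representations of no-slip flows are given in \cite{BRV,CI}.

Two ideas in our proof come from elsewhere. Once written with the projection $P$, the linear deterministic part of the scheme is a product formula of the kind studied by Kato \cite{Kato}. The elliptic projection and the duality argument of Lemma \ref{lem:ritz} are borrowed from the analysis of finite elements \cite{Wheeler,HR}.

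\subsection{Second main result: convergence in dimension three}

Let $d=3$. A vortex now has a vector strength $\Gamma\in\R^3$. To \emph{sample} a vector measure $\lambda$ of total variation $\ell$, draw $\lceil N\ell\rceil$ independent points with law $|\lambda|/\ell$, and give the point $x$ the strength $\frac{\ell}{\lceil N\ell\rceil}\frac{d\lambda}{d|\lambda|}(x)$. The result has mean $\lambda$ and strengths of modulus at most $h$. Let $F_A$ be a smooth map on $3\times3$ matrices, bounded with all its derivatives, and equal to the identity on $\{|X|\le A\}$. We write $\nabla U=(\partial_jU_i)_{ij}$.

Let $\omega^0$ be a sample of $\curl u_0$. Given $\omega^n=\sum_i\Gamma_i\Dirac_{X_i}$, set
\[
U^n=V^N*\curl(-\Delta)^{-1}\omega^n,\qquad Y_i=X_i+kU^n(X_i),\qquad \Gamma_i'=\Gamma_i+kF_A(\nabla U^n(X_i))\,\Gamma_i .
\]
Decompose the corresponding field of Gaussian blobs in $L^2(\R^3)$ as
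\begin{equation}\label{eq:3d}
S\sum_i\Gamma_i'\Dirac_{Y_i}=\curl y+\nabla q,\quad \nabla\cdot y=0,\qquad\text{and put}\quad \gamma=-\nn\times Py-q\,\nn\quad\text{on }\partial D .
\end{equation}
The family $\omega^{n+1}$ consists of the vortices $(Y_i+\sqrt{2k}\,\mathcal G_i^n,\Gamma_i')$ that fall in $D$, together with an independent sample of $\gamma\sigma$. The tangential part of $\gamma$ cancels the slip. Its normal part is there because a finite family of vortices is not divergence-free.

\begin{theorem}\label{th:3d}
Let $u\in C^3([0,T]\times\overline D)$ solve \eqref{eq:NS} in dimension three. Let $A\ge1+\sup_{t\le T}\|\nabla u_t\|_\infty$ and $0<\alpha<\frac1{20}$. There is $C$ such that, for all $N$,
\[
\PP\Big(\max_{nk\le T}\|U^n-u_{nk}\|>CN^{-\alpha}\Big)\le C\,N^{-(1-20\alpha)} .
\]
\end{theorem}

The bound on $\alpha$ comes from crude estimates, which we have not optimised.

\paragraph{Related works.}
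Three-dimensional vortex methods with creation go back to Chorin \cite{Chorin3}. Convergence results in the whole space are due to Esposito and Pulvirenti \cite{EP} and to Fontbona \cite{Fontbona}. We know of none with a no-slip wall. A cut-off that depends on the limit solution is also used in \cite{ORT}.

\subsection{Organisation of the paper}

Theorems \ref{th:conv} and \ref{th:rate} are proved in Section \ref{sec:2d}, and Theorem \ref{th:3d} in Section \ref{sec:3d}. Both sections use two deterministic lemmas, which are stated at the start of Section \ref{sec:2d} and proved in the Appendix.

\section{Convergence in dimension two}\label{sec:2d}

The next two lemmas hold for $d\in\{2,3\}$ and $\delta\le\frac12$. In the first, $\phi$ is a Schwartz function, $\phi_\delta=\delta^{-d}\phi(\cdot/\delta)$, and constants may depend on $\phi$. Applying it to the derivatives of $\phi$ shows that each further derivative of $\phi_\delta*f$ costs a factor $\delta^{-1}$.

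\begin{lemma}\label{lem:basic}
Let $f\in L^2(\R^d)$ and $0<\theta\le1$.
\begin{enumerate}[label=(\roman*)]
\item We have $[f]\le\min(\delta^{-1}\|f\|,\|\nabla f\|)$ and $\|f-S_\theta f\|\le\delta[f]$. Moreover $\|\nabla\phi_\delta*f\|\le C[f]$ and $\|\phi_\delta*f\|_{L^2(\partial D)}\le C\delta^{-1/2}\|f\|$.
\item If $d=2$, then $\|\phi_\delta*f\|_4+\delta^{1/2}\|\phi_\delta*f\|_\infty\le C\|f\|_*$. If $d=3$, then $\|\phi_\delta*f\|_\infty\le C\delta^{-1/2}[f]$.
\item If $f$ vanishes outside $D$, then $\|f\|\le C[f]$ and $\|S_\theta f\|_{L^2(\partial D)}\le C\theta^{-1/4}\delta^{1/2}[f]$. If also $d=2$, then $\|\phi_\delta*f\|_\infty\le C\sqrt{\log(1/\delta)}\,[f]$.
\item If $y\in L^2(\R^d)$ is smooth and divergence-free, the inner trace of $Py$ satisfies $\|Py\|_{L^2(\partial D)}\le C\|y\|_{L^2(\partial D)}$.
\end{enumerate}
\end{lemma}

By (iii), $\cE$ is coercive on $\HH$. For $w$ in the domain of $L$, we may thus define $Rw\in\HH$ by
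\[
\cE(Rw,z)=\langle Lw,z\rangle\qquad\text{for all }z\in\HH .
\]

\begin{lemma}\label{lem:ritz}
For $w$ in the domain of $L$,
\begin{equation}\label{eq:ritz}
\|Rw-w\|+\|V^N*w-w\|+\delta^{1/2}\big([Rw-w]+\|\nabla(V^N*w-w)\|\big)\le C\delta\|w\|_{H^2(D)} .
\end{equation}
If $w$ is a $C^3$ solution of \eqref{eq:NS} on a compact time interval and $w^n=w_{nk}$, then for $z\in\HH$,
\begin{equation}\label{eq:cons}
\big|\langle Rw^{n+1}-SRw^n,z\rangle+k\langle w^n\cdot\nabla w^n,Sz\rangle\big|\le C_w\,k\,\delta\,[z].
\end{equation}
\end{lemma}

\subsection{Decomposition of the error}

From now on in this section, $d=2$ and $\alpha<\frac25$, so that $h\le\delta^{5/2}$. We fix a small $\eps>0$ and a solution $w\in C^3([0,T+1]\times\overline D)$ of \eqref{eq:NS} with $\|w_0\|\le\|u_0\|$. Its extension by zero is Lipschitz in space.

To reach rough data we must track how constants depend on $w$. Constants $C$ depend only on $D,V,T,\alpha,\eps$. Constants $C_0$ may also depend on $\|u_0\|$. Constants $C_w$ may also depend on $w$ and on $\sup_N\|u_0^N\|$. We always take $N$ large enough, depending on all these data. Put
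\[
n_T=\lceil T/k\rceil,\qquad \kappa=\delta+h\delta^{-2}\le2\delta^{1/2},\qquad a_n=(1+\|\nabla w^n\|)^{1/2},\qquad p^n=Rw^n-w^n .
\]
By the energy equality and \eqref{eq:ritz},
\begin{equation}\label{eq:ref}
\sum_{n<n_T}ka_n^4\le C_0,\qquad \|Rw^n\|_*\le C_0a_n,\qquad [Rw^n]\le a_n^2,\qquad \|p^n\|+\delta^{1/2}[p^n]\le C_w\delta .
\end{equation}

Let $\cF_n$ be generated by $\mu^0$ and the Gaussian vectors of the steps before $n$. Set $\Phi^n=\mathrm{id}+kU^n$ and
\[
\bar\mu^0=\EE\mu^0,\qquad \bar\mu^{n+1}=\EE[\mu^{n+1}\mid\cF_n]=S(\Phi^n_\#\omega^n),\qquad y^{n+1}=K*\bar\mu^{n+1}.
\]
As $\omega^n$ has mass zero, $y^{n+1}$ is smooth and belongs to $L^2(\R^2)$. By \eqref{eq:proj}, $\cK\bar\mu^{n+1}=Py^{n+1}$ and $\cK\bar\mu^0=u_0^N$.

A point vortex has infinite energy. For the analysis only, let $\tau=h\delta^7$, and define $\cK_\tau$ by \eqref{eq:K} with $G_D$ replaced by $\int_\tau^\infty e^{t\Delta_D}dt$. We introduce the following elements of $\HH$:
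\[
\xi^n=\cK_\tau(\mu^n-\bar\mu^n),\qquad v^n=\cK\bar\mu^n+\xi^n,\qquad \bar e^n=\cK\bar\mu^n-Rw^n,\qquad e^n=v^n-Rw^n=\bar e^n+\xi^n .
\]
The Dirichlet heat kernel is at most $(4\pi t)^{-1}$ and decays exponentially in $t$. Hence
\[
\|\cK_\tau\Dirac_x\|^2\le C+\one_D(x)\int_{2\tau}^\infty e^{t\Delta_D}(x,x)\,dt\le C\log N .
\]
Given $\cF_{n-1}$, the field $\xi^n$ is a sum of $Nm_n$ independent centred terms. Therefore, with $\cF_{-1}$ trivial,
\begin{equation}\label{eq:noise}
\EE[\xi^n\mid\cF_{n-1}]=0,\qquad \EE\big[\|\xi^n\|^2\mid\cF_{n-1}\big]\le Chm_n\log N .
\end{equation}

Let $\eta\in(0,1]$ be a small number, to be chosen \emph{independently of $w$}. Define
\[
Z_n=\max_{j\le n}\|e^j\|^2+\sum_{j<n}k[e^j]^2,\qquad
\nu=n_T\wedge\min\{n:\ Z_n>\eta\ \text{ or }\ m_n>\delta^{-5}\},\qquad
\cM=\EE\sum_{n<\nu}k\,m_{n+1}.
\]
For fixed $N$ all these variables are bounded, because $m_{n+1}\le Cm_n$. We shall bound $\EE Z_\nu$ in terms of $\cM$, and then $\cM$ in terms of $\EE Z_\nu$.

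\begin{lemma}\label{lem:rem}
Suppose that $m_n\le\delta^{-5}$, and let $r^n=\omega^n-\curl v^n$. Then
\begin{equation}\label{eq:rem}
|\langle r^n,\chi\rangle|\le h\|\nabla\chi\|_{L^1(\partial D)}+2h\delta^2\|\Delta\chi\|_\infty .
\end{equation}
Moreover $U^n=V^N*v^n+U_r^n$, where $\|\nabla^jU_r^n\|\le C_jh\delta^{-1/2-j}$ for every $j\ge0$.
\end{lemma}

\begin{proof}
We have $\cK\mu^n-v^n=\nabla^\perp\psi$ with $\psi=\int_0^\tau e^{t\Delta_D}\big(\one_D(\mu^n-\bar\mu^n)\big)dt$, and $\|\psi\|_1\le2\tau m_n\le2h\delta^2$. Together with \eqref{eq:quant}, this gives \eqref{eq:rem}. The field $U_r^n=K*V^N*r^n$ is divergence-free. Test $\nabla^jU^n_r$ against $g=\nabla^\perp\chi$ and move the convolution and the derivatives onto $\chi$. By \eqref{eq:rem} and Lemma \ref{lem:basic}(i), the result is at most $C(h\delta^{-1/2-j}+h\delta^{-j})\|g\|$.
\end{proof}

\subsection{One step of the scheme}

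\begin{lemma}\label{lem:step}
If $\eta$ is small enough and $n<\nu$, then for every divergence-free $g\in L^2(\R^2)$,
\begin{equation}\label{eq:step}
\langle y^{n+1},g\rangle=\langle v^n-k\,w^n\cdot\nabla w^n,Sg\rangle+k\,\cR^n(S_{1/2}g).
\end{equation}
Here $\cR^n$ is a linear form that satisfies, with $e=e^n$,
\begin{equation}\label{eq:R}
|\cR^n(g)|\le C_w\kappa\big(\|g\|+[g]\big)+C_0\big(a_n+\|e\|_*\big)\big(\|e\|_*[g]+[e]\,\|g\|_*\big)+C_0a_n^2\,\|e\|_*\|g\|_* .
\end{equation}
\end{lemma}

\begin{proof}
We drop the index $n$. Given $g$, let $z=S_{1/2}g=\nabla^\perp\chi$, and define $\cR$ by
\[
\langle\omega,\chi\circ\Phi\rangle=\langle v-k\,w\cdot\nabla w,z\rangle+k\cR(g).
\]
Then \eqref{eq:step} follows from the definition of $y^{n+1}$. We prove \eqref{eq:R} using $\omega=\curl v+r$ and $\|v\|\le C_0$.

\smallskip
\textbf{Step 1: the flow map.} Let $M=\sum_{j=0}^2\delta^j\|\nabla^jU\|_\infty$. We have $U=V^N*(w+p+e)+U_r$. Lemma \ref{lem:rem} and the Gagliardo--Nirenberg inequalities give
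\begin{equation}\label{eq:Ur}
\|\nabla^jU_r\|_\infty\le Ch\delta^{-3/2-j},\qquad \|\nabla U_r\|_4\le Ch\delta^{-2}.
\end{equation}
By Lemma \ref{lem:basic}(ii) and \eqref{eq:ref}, it follows that
\begin{equation}\label{eq:M}
M\le C_w+C\delta^{-1/2}\|e\|_*\le C_w+C\delta^{-1}\sqrt\eta .
\end{equation}
For small $\eta$ we get $k\|\nabla U\|_\infty\le\delta M\le\frac12$. The maps $\mathrm{id}+skU$, $0\le s\le1$, are then bi-Lipschitz with universal constants. Composition with them is uniformly bounded on $L^2$ and on $H^1$.

\smallskip
\textbf{Step 2: the remainder $r$.} By \eqref{eq:rem} and the trace theorem,
\[
|\langle r,\chi\circ\Phi\rangle|\le Ch\|z\|_{H^1}+Ch\delta^2\big(\|\nabla z\|_\infty+M\|z\|_\infty\big)\le Ch\big(\|g\|+[g]\big).
\]
After division by $k$, this is covered by the first term of \eqref{eq:R}.

\smallskip
\textbf{Step 3: the time discretisation.} Since $\nabla\cdot U=0$, we have $\nabla^\perp(\chi\circ\Phi)=(I-k\nabla U)\,z\circ\Phi$. Taylor's formula gives
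\[
\big\|\nabla^\perp(\chi\circ\Phi)-z-k(U\cdot\nabla z-z\cdot\nabla U)\big\|\le Ck^2M^2\big(\|\nabla^2z\|+\delta^{-1}\|\nabla z\|\big)\le Ck\,\delta M^2[g].
\]
By \eqref{eq:M}, $\delta M^2\le C_w\delta+C\|e\|_*^2$, so this error is covered by \eqref{eq:R}. It remains to compare
\[
b(v,U):=\langle v,\,U\cdot\nabla z-z\cdot\nabla U\rangle\qquad\text{with}\qquad b(w,w)=-\langle w\cdot\nabla w,z\rangle .
\]

\textbf{Step 4: the quadratic term.} First, $|b(v,U_r)|\le C_0h\delta^{-2}\|z\|_{H^1}$ by \eqref{eq:Ur}. Next, put $b^N(f,f')=b(f,V^N*f')$. We claim that
\begin{equation}\label{eq:tri}
|b^N(f,f')|\le C\|f\|_*\big(\|f'\|_*[g]+[f']\,\|g\|_*\big).
\end{equation}
Indeed, by Lemma \ref{lem:basic} and H\"older's inequality, the field $Q=(V^N*f')\cdot\nabla z-z\cdot\nabla(V^N*f')$ satisfies
\[
\|Q\|_{4/3}+\delta^{1/2}\|Q\|\le C\big(\|f'\|_*[g]+[f']\,\|g\|_*\big).
\]
We also have $\|Sf\|_4\le C\|f\|_*$ and $\|f-Sf\|\le\delta[f]\le\delta^{1/2}\|f\|_*$. Writing $f=Sf+(f-Sf)$ proves the claim.

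Since $v=Rw+e$ and $Rw=w+p$,
\begin{align*}
b^N(v,v)-b(w,w)={}&\big\{b^N(Rw,e)+b^N(e,Rw)+b^N(e,e)\big\}\\
&+b(w,V^N*Rw-w)+b^N(p,w)+b^N(p,p).
\end{align*}
By \eqref{eq:tri} and \eqref{eq:ref}, the terms in braces give the last two terms of \eqref{eq:R}, and $|b^N(p,p)|\le C_w\delta^{5/4}(\|g\|+[g])$. As $w$ is Lipschitz, $|b^N(p,w)|\le C_w\|p\|\,\|z\|_{H^1}$. An integration by parts gives likewise $|b(w,U')|\le C_w\|U'\|\,\|z\|_{H^1}$ for $U'=V^N*Rw-w$. Both $\|p\|$ and $\|U'\|$ are at most $C_w\delta$, which completes the proof.
\end{proof}

\subsection{The energy estimate}

\begin{lemma}\label{lem:energy}
If $\eta$ is small enough, then
\[
\EE Z_\nu\le C_0\|u_0^N-w_0\|^2+C_w\kappa^2+C_0\,h\,(m_0+\delta^{-2}\cM)\log N .
\]
\end{lemma}

\begin{proof}
Let $n<\nu$, $e=e^n$ and $z=\bar e^{n+1}=Py^{n+1}-Rw^{n+1}$. Take $g=z$ in \eqref{eq:step} and use \eqref{eq:cons}. This yields
\[
\|z\|^2=\langle Se,z\rangle+kF,
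\]
where $|F|$ is bounded by the right-hand side of \eqref{eq:R} with $g=z$. The inequality $[\,\cdot\,]\le\delta^{-1}\|\cdot\|$ first gives the rough bound
\[
\|z\|\le\|e\|+C_0\|e\|^2+C_w\delta^{1/2}\le3\sqrt\eta .
\]
Since $S$ is a nonnegative operator, $2\langle Se,z\rangle\le\langle Se,e\rangle+\langle Sz,z\rangle$. With $X=[e]^2+[z]^2$ and $Y=\|e\|^2+\|z\|^2$, we deduce that
\begin{equation}\label{eq:diss}
\|z\|^2+kX\le\|e\|^2+2kF .
\end{equation}
Both $\|e\|_*$ and $\|z\|_*$ are at most $(XY)^{1/4}$, and $\|z\|\le C[z]$. Therefore
\[
2|F|\le C_w\kappa X^{1/2}+C_0\big(a_nX^{3/4}Y^{1/4}+XY^{1/2}+a_n^2X^{1/2}Y^{1/2}\big)\le\tfrac12X+C_0a_n^4Y+C_w\kappa^2 .
\]
The last step uses Young's inequality and $Y\le10\eta$, with $\eta$ small in terms of $C_0$. As $ka_n^4$ is small for large $N$, we obtain
\begin{equation}\label{eq:onestep}
\|\bar e^{n+1}\|^2+\tfrac k2[e^n]^2\le(1+C_0ka_n^4)\|e^n\|^2+C_wk\kappa^2 .
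\end{equation}
Now $\|e^{n+1}\|^2=\|\bar e^{n+1}\|^2+2\langle\bar e^{n+1},\xi^{n+1}\rangle+\|\xi^{n+1}\|^2$. Set
\[
I=\sum_{n<\nu}\|\xi^{n+1}\|^2,\qquad I^*=\max_{l\le\nu}\Big|\sum_{n<l}\langle\bar e^{n+1},\xi^{n+1}\rangle\Big| .
\]
The discrete Gr\"onwall lemma and \eqref{eq:ref} give $Z_\nu\le C_0(\|e^0\|^2+I+I^*)+C_w\kappa^2$. The sum in $I^*$ is a martingale, since $\bar e^{n+1}$ is $\cF_n$-measurable. By Davis' inequality and \eqref{eq:onestep},
\[
\EE I^*\le C\,\EE\Big[\max_{n<\nu}\|\bar e^{n+1}\|\,I^{1/2}\Big]\le\big(C_0\EE Z_\nu+C_w\kappa^2\big)^{1/2}(\EE I)^{1/2}.
\]
Hence $\EE Z_\nu\le C_0(\EE\|e^0\|^2+\EE I)+C_w\kappa^2$. We conclude with \eqref{eq:noise} and $e^0=u_0^N-w_0-p^0+\xi^0$.
\end{proof}

\subsection{The number of vortices}

We first bound the number of births.

\begin{lemma}\label{lem:birth}
On the event $\{n<\nu\}$,
\[
\EE\big[\|\gamma[\mu^{n+1}]\|_{L^1(\partial D)}\mid\cF_n\big]\le C_w\big(\delta+\delta^{1/2}[e^n]\big)+C\,\frac{hm_{n+1}}\delta+C\Big(\frac{hm_{n+1}\log N}\delta\Big)^{1/2}.
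\]
\end{lemma}

\begin{proof}
\textbf{Step 1: the mean slip.} In \eqref{eq:R}, use $[g]\le\delta^{-1}\|g\|$, $\|e\|\le1$ and $\|e\|_*\le C[e]$. This gives $k|\cR^n(g)|\le C_w\delta(\kappa+[e^n])\|g\|$. By \eqref{eq:step} we can therefore write
\[
y^{n+1}=Sw^n+S(p^n+e^n)+S_{1/2}\rho,\qquad \|\rho\|\le C_w\delta(\kappa+[e^n]).
\]
On $\partial D$ we have $|Sw^n|\le C_w\delta$, because $w^n$ is Lipschitz and vanishes there. For the other two terms we apply Lemma \ref{lem:basic}(iii) and (i) respectively. By \eqref{eq:ref} and $\kappa\le2\delta^{1/2}$,
\[
\|y^{n+1}\|_{L^2(\partial D)}\le C_w\big(\delta+\delta^{1/2}[e^n]\big).
\]
By Lemma \ref{lem:basic}(iv), the same bound holds for $\gamma[\bar\mu^{n+1}]$, which is the slip of $Py^{n+1}$.

\smallskip
\textbf{Step 2: the fluctuation.} The Poisson kernel has integral $1$ and satisfies $0\le\mathsf p(x,\cdot)\le C/\dist(x,\partial D)$. Thus
\[
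\|\gamma_x\|_{L^1(\partial D)}\le C,\qquad \|\gamma_x\|^2_{L^2(\partial D)}\le C+C/\dist(x,\partial D).
\]
Given $\cF_n$, the positions $Y_i$ of the vortices of $\mu^{n+1}$ are independent Gaussian vectors of covariance $2kI$. Hence $\PP(\dist(Y_i,\partial D)\le t\mid\cF_n)\le Ct/\delta$ for all $t>0$. Split $\gamma_x$ according to whether $\dist(x,\partial D)\le h$ or not. The first part contributes at most $Ch\cdot Nm_{n+1}\cdot h/\delta$ to the mean $L^1$ norm of $\gamma[\mu^{n+1}-\bar\mu^{n+1}]$. By independence, the second part contributes at most $Ch^2\cdot Nm_{n+1}\cdot\delta^{-1}\log N$ to its mean squared $L^2$ norm.
\end{proof}

Next we show that the new vortices do not live long.

\begin{lemma}\label{lem:life}
Let $\eta$ be small enough. Consider a vortex created at a step $j<\nu$, and let $\ell$ be $k$ times the number of steps $n<\nu$ at which it belongs to $\omega^n$. Then $\EE[\ell\mid\cF_j]\le C_w\,\delta N^\eps$.
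\end{lemma}

\begin{proof}
Continue the vortex after its removal, with fresh Gaussian vectors, by
\[
X_{n+1}=X_n+k\beta_n+\sqrt{2k}\,\mathcal G_n,\qquad \beta_n=\one_{\{n<\nu\}}U^n(X_n),\qquad j\le n<n_T .
\]
For $n<\nu$, Lemma \ref{lem:basic}(iii) gives $\|U^n\|_\infty\le C_w+C\sqrt{\log N}\,[e^n]$. Also $\sum_{n<\nu}k[e^n]^2\le2\eta$, since the last term is at most $\|e^{\nu-1}\|^2$. So, surely,
\[
\sum_nk|\beta_n|^2\le\Sigma:=C_w+C\eta\log N .
\]
We work conditionally on $\cF_j$. Let $\mathbb Q$ have density $\exp\big(-\sum_n\sqrt{k/2}\,\beta_n\cdot\mathcal G_n-\frac k4\sum_n|\beta_n|^2\big)$. Under $\mathbb Q$, the sequence $(X_n)$ is a Gaussian random walk with steps of covariance $2kI$, started on $\partial D$. Moreover $\EE_{\mathbb Q}(d\PP/d\mathbb Q)^s\le e^{s^2\Sigma/4}$ for $s\ge1$.

Let $\varsigma$ be the first $i\ge1$ such that $X_{j+i}\notin D$ or $j+i=n_T$. Then $\ell\le k\varsigma\le T+1$. Choose $\Theta\in C_c^\infty(\R^2)$ with $\Delta\Theta=-1$ on $\overline D$ and $\Theta=0$ on $\partial D$. On $\overline D$ we have $\Theta\ge0$ and $S\Theta\le\Theta-k/2$. Since $X_{j+\varsigma-1}\in\overline D$, optional stopping gives
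\[
\tfrac k2\,\EE_{\mathbb Q}\varsigma\le-\EE_{\mathbb Q}\Theta(X_{j+\varsigma})\le C\,\EE_{\mathbb Q}\max_n|X_{n+1}-X_n|\le C\delta\sqrt{\log N}.
\]
By H\"older's inequality, $\EE[\ell\mid\cF_j]\le C(\delta\sqrt{\log N})^{1-1/s}e^{s\Sigma/4}$. Take $s$ large and then $\eta$ small, both independently of $w$.
\end{proof}

\subsection{Proof of Theorems \ref{th:conv} and \ref{th:rate}}

Take $\eps$ such that $7\eps<1-\frac52\alpha$ and $6\eps<\alpha$, and fix $\eta$ as in the preceding lemmas.

\smallskip
\textbf{Step 1: closing the estimates.} The initial vortices contribute at most $(T+1)m_0$ to $\cM$. By Lemma \ref{lem:life}, the others contribute at most
\[
C_w\,\delta N^\eps\ \EE\sum_{j<\nu}\|\gamma[\mu^j]\|_{L^1(\partial D)}.
\]
The term $j=0$ of the sum is at most $Cm_0$. For $j\ge1$ we use Lemma \ref{lem:birth} and the Cauchy--Schwarz inequality. This gives
\[
\cM\le C_wN^\eps\Big(1+m_0+\delta^{-1/2}(\EE Z_\nu)^{1/2}+h\delta^{-2}\cM+(h\delta^{-3}\cM\log N)^{1/2}\Big).
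\]
Since $h\delta^{-2}\le N^{-1/5}$, we can absorb $\cM$ and obtain
\begin{equation}\label{eq:count}
\cM\le C_wN^{3\eps}\Big(1+m_0+h\delta^{-3}+\delta^{-1/2}(\EE Z_\nu)^{1/2}\Big).
\end{equation}
Insert this into Lemma \ref{lem:energy} and use Young's inequality:
\begin{equation}\label{eq:master}
\EE Z_\nu\le C_0\|u_0^N-w_0\|^2+C_w\,\epsilon_N,\qquad
\epsilon_N:=\delta^2+N^{7\eps}\big((1+m_0)\,h\delta^{-2}+h^2\delta^{-5}\big).
\end{equation}
As $m_0\le\delta^{-1/2}$ and $h\delta^{-5/2}=N^{-(1-5\alpha/2)}$, we have $\epsilon_N\to0$. In particular $\EE Z_\nu\le C_w$, and \eqref{eq:count} gives $\cM\le C_w\delta^{-1}$.

\smallskip
\textbf{Step 2: removing the stopping time.} Let $\Omega_N=\{Z_\nu\le\eta,\ m_\nu\le\delta^{-5}\}$. By Markov's inequality,
\begin{equation}\label{eq:good}
\PP(\Omega_N^c)\le\eta^{-1}\EE Z_\nu+\delta^5k^{-1}\cM\le C_0\|u_0^N-w_0\|^2+C_w\epsilon_N .
\end{equation}
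On $\Omega_N$ we have $\nu=n_T$. There, Lemma \ref{lem:rem} and \eqref{eq:ritz} give, for all $n\le n_T$,
\begin{equation}\label{eq:final}
\|U^n-w^n\|\le\|e^n\|+C_w\delta,\qquad \|\nabla(U^n-w^n)\|\le C[e^n]+C_w\delta^{1/2}.
\end{equation}

\textbf{Step 3: smooth solutions.} Under the assumptions of Theorem \ref{th:rate}, take $w=u$. Then \eqref{eq:master}--\eqref{eq:final} yield
\[
\EE\Big[1\wedge\sup_{t\le T}\|U^{(N)}_t-u_t\|^2\Big]\le C_w\epsilon_N\le C_wN^{-2\varrho+7\eps}.
\]
If $\alpha\le\frac13$, then $h\delta^{-3}\le1$ and $\epsilon_N\le C_wN^{7\eps}\delta$, so \eqref{eq:count} gives $\cM\le C_wN^{7\eps}$. The family $\omega^n$ has $Nm_{n+1}$ vortices, and we apply Markov's inequality on $\Omega_N$. Since $\eps$ is arbitrarily small, Theorem \ref{th:rate} is proved.

\smallskip
\textbf{Step 4: data of finite energy.} Take $w=u_{t_0+\,\cdot}$ with $t_0>0$. This is a smooth solution with $\|w_0\|\le\|u_0\|$. By \eqref{eq:master}--\eqref{eq:final},
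\[
\limsup_{N\to\infty}\EE\Big[1\wedge\Big(\sup_{t\le T}\|U^{(N)}_t-w_t\|^2+\int_0^T\|\nabla U^{(N)}_t-\nabla w_t\|^2dt\Big)\Big]\le C_0\|u_0-u_{t_0}\|^2 ,
\]
and $C_0$ does not depend on $t_0$. As $t_0\to0$, the right-hand side vanishes and $w\to u$ in $C([0,T];\HH)\cap L^2(0,T;H^1_0(D))$. Theorem \ref{th:conv} follows. \qed

\section{Convergence in dimension three}\label{sec:3d}

We prove Theorem \ref{th:3d}. Constants $C$ may now depend on $u$ and $F_A$, and $N$ is large. We write $u^n=u_{nk}$, and we fix an open ball $B$ containing $\overline D$.

\smallskip
\textbf{Step 1: the projection.} We work with pairs $f=(v,q)\in L^2(\R^3;\R^3\times\R)$ such that $\nabla\cdot v=0$, and we set $\cC f=\curl v+\nabla q$. Each such pair $z$ has the form $(\curl\chi_z,-\nabla\cdot\chi_z)$ for a unique $\chi_z\in L^6$ with $\|\nabla\chi_z\|=\|z\|$. Then $\langle\cC f,\chi_z\rangle=\langle f,z\rangle$. By Plancherel's theorem,
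\begin{equation}\label{eq:dual}
|\langle\cC f,\Psi\rangle|\le C[f]\,\|\Psi\|_\delta,\qquad\text{where }\ \|\Psi\|_\delta:=\|\Psi\|+\delta\|\nabla\Psi\| .
\end{equation}
Let $f^0=(u_0,0)$ and, with the notation of \eqref{eq:3d}, let $f^{n+1}=(Py,\one_Dq)$. This is the orthogonal projection of $(y,q)$ onto $\HH\times L^2(D)$. The sheet $\gamma$ was chosen so that $\cC f^{n+1}=\one_D\,\cC(y,q)+\gamma\sigma$. Hence
\[
\omega^n=\cC f^n+\xi^n,
\]
where $\xi^n$ is supported in $\overline D$ and, given the past, is a sum of independent centred terms. Put $p^n=Ru^n-u^n$ and $e^n=f^n-(Ru^n,0)$. We consider the property
\[
(\mathbf H_n):\qquad \|e^n\|\le\delta^{3/4}\quad\text{and}\quad\|\xi^n\|_{H^{-2}}\le\delta^7 .
\]
In Steps 2 to 4 we assume $(\mathbf H_n)$ and drop the index $n$.

\smallskip
\textbf{Step 2: the velocity and the test function.} Write $U=W+E$ with $W=V^N*u$, and set $\Lambda=[e]+\delta^{1/2}\le2\delta^{-1/4}$. Since $\xi$ has compact support, its contribution to $\nabla^jU$ has $L^2$ norm at most $C\delta^{-1-j}\|\xi\|_{H^{-2}}$. Lemmas \ref{lem:basic} and \ref{lem:ritz} then give
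\begin{equation}\label{eq:E}
\|E\|\le C(\|e\|+\delta),\qquad \|E\|_6+\|\nabla E\|_\delta\le C\Lambda,\qquad M:=1+\sum_{j\le3}\delta^j\|\nabla^jU\|_\infty\le C\delta^{-1/2}\Lambda .
\end{equation}
In particular $k\|\nabla U\|_\infty\le C\delta^{1/4}$, so the maps $\mathrm{id}+skU$, $0\le s\le 1$, are uniformly bi-Lipschitz. Moreover $\|\nabla W\|_\infty\le A-1$ and $\|\nabla^2W\|_\infty\le C/\delta$.

For a pair $z$, let $\chi=S\chi_z$. Then $\|\chi\|_6+\|\nabla\chi\|\le C\|z\|$ and $\|\nabla^2\chi\|_\delta\le C[z]$. The Gagliardo--Nirenberg inequalities give
\begin{equation}\label{eq:chi}
\|\chi\|_\infty+\|\nabla\chi\|_3+\delta\|\nabla\chi\|_\infty+\delta\|\nabla^2\chi\|_3\le C\|z\|_* .
\end{equation}
By \eqref{eq:3d},
\begin{equation}\label{eq:weak3}
\langle(y,q),z\rangle=\langle\cC f+\xi,\widetilde\chi\rangle,\qquad \widetilde\chi=\big(I+kF_A(\nabla U)\big)^T\,\chi\circ(\mathrm{id}+kU).
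\end{equation}
Since $M\le\delta^{-1}$, the chain rule gives $\|\widetilde\chi\|_{H^1(B)}\le C\delta^{-1}\|z\|$ and $\|\widetilde\chi\|_{H^2(B)}\le C\delta^{-4}\|z\|$. This has two consequences. First,
\begin{equation}\label{eq:xi3}
|\langle\xi,\widetilde\chi\rangle|\le Ck\,\delta\|z\| .
\end{equation}
Second, $\|(y,q)\|\le C\delta^{-1}$. The same computation with $\chi=S\partial_j\chi_z$ gives $\|\nabla(y,q)\|\le C\delta^{-2}$. By Lemma \ref{lem:basic}(iv) and the trace theorem,
\begin{equation}\label{eq:gamma3}
\|\gamma\|_{L^1(\partial D)}\le C\delta^{-2}.
\end{equation}

\textbf{Step 3: the nonlinear term.} Write $\widetilde\chi=\chi+k(\Psi[U]+\Xi^T\chi+\Psi')$, where
\[
\Psi[U]=U\cdot\nabla\chi+(\nabla U)^T\chi=\nabla(U\cdot\chi)-U\times\curl\chi,\qquad \Xi=F_A(\nabla U)-\nabla U .
\]
Let $\widetilde f=f-(u,0)=e+(p,0)$, so that $[\widetilde f]\le C\Lambda$. We estimate the three terms in turn.

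By Taylor's formula, $\|\Psi'\|_\delta\le C\delta M^2\|z\|\le C\Lambda^2\|z\|$. Since $[f]\le C\delta^{-1/4}$ and $[f]\le C+[e]$, \eqref{eq:dual} gives
\[
|\langle\cC f,\Psi'\rangle|\le C\big(\delta+[e]+\delta^{-1/4}[e]^2\big)\|z\| .
\]

The matrix $\Xi$ vanishes where $|\nabla E|<1$. Hence $|\Xi|\le C\min(|\nabla E|,|\nabla E|^2)$ and $\delta|\nabla\Xi|\le C(|\nabla E|+\delta|\nabla^2E|)$. It follows that $\|\Xi\|_1\le C\Lambda^2$ and $\|\Xi\|_\delta\le C\Lambda$. As $\curl u$ is bounded, \eqref{eq:dual} and \eqref{eq:chi} give
\[
|\langle\cC f,\Xi^T\chi\rangle|\le C\|\Xi\|_1\|\chi\|_\infty+C\Lambda\|\Xi^T\chi\|_\delta\le C\Lambda^2\|z\|_* .
\]

For the main term, we use the decomposition
\[
\langle\cC f,\Psi[U]\rangle=\langle\curl u,\Psi[U]\rangle+\langle\cC\widetilde f,\Psi[E]\rangle+\langle\cC e,\Psi[W]\rangle+\langle\curl p,\Psi[W]\rangle .
\]
The first term equals $-\langle\curl u\times U,\curl\chi\rangle$. This differs from $-\langle u\cdot\nabla u,\curl\chi\rangle$ by at most $C\|U-u\|\,\|z\|\le C(\|e\|+\delta)\|z\|$. By \eqref{eq:E} and \eqref{eq:chi}, $\|\Psi[E]\|_\delta\le C\Lambda\|z\|_*$, so the second term is bounded by $C\Lambda^2\|z\|_*$. Since $\|\Psi[W]\|_\delta\le C\|z\|$, the third is bounded by $C[e]\,\|z\|$. The fourth equals $-\langle p,\curl(W\times\curl\chi)\rangle$ and is bounded by $C\delta(\|z\|+[z])$.

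\smallskip
\textbf{Step 4: the energy estimate.} Take $z=e^{n+1}\in\HH\times L^2(D)$. Then $\langle(y,q),z\rangle=\langle f^{n+1},z\rangle$. We combine \eqref{eq:weak3}, \eqref{eq:xi3}, Step 3 and \eqref{eq:cons}, and use Lemma \ref{lem:basic}(iii) and $\|z\|_*\le\delta^{-1/2}\|z\|$. This yields
\[
\|z\|^2=\langle Se,z\rangle+kF,\qquad |F|\le C\big(\delta[z]+[e]\,\|z\|+\delta^{-1/2}[e]^2\|z\|\big).
\]
As $[e]\le\delta^{-1/4}$, we first get $\|z\|\le\|e\|+C\delta\le2\delta^{3/4}$. Therefore $2|F|\le[e]^2+[z]^2+C(\|z\|^2+\delta^2)$. Arguing as for \eqref{eq:diss}, we conclude that
\begin{equation}\label{eq:gron3}
\|e^{n+1}\|^2\le(1+Ck)\|e^n\|^2+Ck\delta^2 .
\end{equation}

\textbf{Step 5: conclusion.} We have $\|e^0\|\le C\delta$ by \eqref{eq:ritz}. Suppose that $(\mathbf H_0),\dots,(\mathbf H_n)$ hold, with $(n+1)k\le T$. Then \eqref{eq:gron3} gives $\|e^{n+1}\|\le C\delta\le\delta^{3/4}$. By \eqref{eq:gamma3}, at most $CN\delta^{-4}$ vortices have been created up to step $n+1$. Since $F_A$ is bounded, their strengths never exceed $Ch$. Dirac masses are bounded in $H^{-2}(\R^3)$, so the conditional second moment of $\|\xi^{n+1}\|_{H^{-2}}$ is at most $Ch\delta^{-4}$. By Chebyshev's inequality, $(\mathbf H_{n+1})$ fails with conditional probability at most $Ch\delta^{-18}$. The same bound holds for $(\mathbf H_0)$.

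Summing over at most $C\delta^{-2}$ steps, we find that with probability at least $1-Ch\delta^{-20}$, the property $(\mathbf H_n)$ and the bound $\|e^n\|\le C\delta$ hold whenever $nk\le T$. On this event, \eqref{eq:E} and \eqref{eq:ritz} give $\|U^n-u^n\|\le C\delta$. \qed

\appendix
\section{Appendix: the deterministic lemmas}

\subsection{Proof of Lemma \ref{lem:basic}}

In Fourier variables, $\cE$ has symbol $k^{-1}(1-e^{-k|\zeta|^2})$. With $\lambda(\zeta)=\min(|\zeta|,\delta^{-1})$, this symbol lies between $\lambda^2/2$ and $\lambda^2$. The first three bounds of (i) follow by comparing symbols. The last one follows from the trace inequality
\begin{equation}\label{eq:trace}
\|F\|_{L^2(\partial D)}^2\le C\|F\|_{L^2(D^c)}\|F\|_{H^1(D^c)} .
\end{equation}

The $L^4$ bound in (ii) is Ladyzhenskaya's inequality combined with (i). For the $L^\infty$ bounds in (ii) and (iii), we apply the Cauchy--Schwarz inequality to $\int|\hat\phi(\delta\zeta)|\,|\hat f|$. We use $\int\lambda|\hat f|^2\le C\|f\|_*^2$ and the elementary bounds
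\[
\int_{\R^2}\frac{|\hat\phi(\delta\zeta)|^2}{\lambda}\le\frac C\delta,\qquad
\int_{\R^3}\frac{|\hat\phi(\delta\zeta)|^2}{\lambda^2}\le\frac C\delta,\qquad
\int_{\R^2\cap\{|\zeta|>1\}}\frac{|\hat\phi(\delta\zeta)|^2}{\lambda^2}\le C\log\frac1\delta .
\]
In the last case, the frequencies $|\zeta|\le1$ contribute $C\|f\|$.

Suppose that $f$ vanishes outside $D$. Then $\|\hat f\|_\infty\le C\|f\|$, so a small fixed ball of frequencies carries at most half of $\|f\|^2$. This gives $\|f\|\le C[f]$. Moreover $\|S_\theta f\|_{L^2(D^c)}\le\|S_\theta f-f\|\le\delta[f]$ and $\|\nabla S_\theta f\|\le C\theta^{-1/2}[f]$. The trace bound in (iii) now follows from \eqref{eq:trace}.

For (iv), we have $Py=y-\nabla\pi$ in $D$, where $\pi$ is harmonic and $\partial_\nn\pi=y\cdot\nn$. We conclude with the Rellich estimate $\|\nabla\pi\|_{L^2(\partial D)}\le C\|\partial_\nn\pi\|_{L^2(\partial D)}$ for harmonic functions; see \cite{JK}. \qed

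\subsection{Proof of Lemma \ref{lem:ritz}}

We use the regularity of the Stokes problem: $L$ is invertible and $\|w\|_{H^2(D)}\le C\|Lw\|$; see \cite[Ch.~I]{Temam}.

The field $\nabla w$ is $\one_D$ times a field of $H^1(\R^d)$. A strip of width $|a|$ around $\partial D$ carries at most $C|a|$ times the squared $H^1$ norm of such a field. Hence, for all $a\in\R^d$,
\begin{equation}\label{eq:transl}
\|\nabla w(\cdot+a)-\nabla w\|^2\le C|a|\,\|w\|_{H^2(D)}^2 .
\end{equation}
Together with $w\in H^1(\R^d)$, this proves the bounds on $V^N*w-w$.

For $z\in\HH$, let $\rho_w(z)=\cE(w,z)-\langle Lw,z\rangle=\cE(w-Rw,z)$. Since $k^{-1}(S-1)=\int_0^1\Delta S_\theta\,d\theta$, Green's formula gives
\[
\rho_w(z)=\int_0^1\Big(\langle\one_D\Delta w,z-S_\theta z\rangle+\int_{\partial D}\partial_\nn w\cdot S_\theta z\,d\sigma\Big)d\theta .
\]
By Lemma \ref{lem:basic}, $|\rho_w(z)|\le C\delta^{1/2}\|w\|_{H^2(D)}[z]$. Taking $z=w-Rw$ proves the bound on $[Rw-w]$.

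Next let $g\in\HH$ and $w'=L^{-1}g$. Then
\[
\langle g,w-Rw\rangle=\cE(Rw',w-Rw)=\rho_w(Rw'-w')+\rho_w(w').
\]
The first term is at most $C\delta\|w\|_{H^2(D)}\|g\|$ by the previous bounds. With $a$ a centred Gaussian vector of covariance $2\theta kI$, the second term equals
\[
\int_0^1\langle\nabla w,(S_\theta-1)\nabla w'\rangle\,d\theta=-\frac12\int_0^1\EE\big\langle\nabla w(\cdot+a)-\nabla w,\ \nabla w'(\cdot+a)-\nabla w'\big\rangle\,d\theta .
\]
By \eqref{eq:transl}, it satisfies the same bound. This completes the proof of \eqref{eq:ritz}.

Finally, if $w$ solves \eqref{eq:NS}, then
\[
\langle Rw^n-SRw^n,z\rangle=k\langle Lw^n,z\rangle=-k\langle\partial_tw_{nk}+w^n\cdot\nabla w^n,z\rangle .
\]
The expression to be bounded in \eqref{eq:cons} is therefore
\[
\big\langle R(w^{n+1}-w^n)-k\,\partial_tw_{nk},z\big\rangle+k\langle w^n\cdot\nabla w^n,Sz-z\rangle .
\]
It remains to apply \eqref{eq:ritz} to $w^{n+1}-w^n$, Taylor's formula in time, and Lemma \ref{lem:basic}(i) and (iii). \qed

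\end{document}
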